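\documentclass[11pt,a4paper]{article}
\usepackage{amsfonts}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\flux}{\operatorname{flux}}

\begin{document}

\title{Positive measures and isoperimetric inequalities\\ for Lipschitz harmonic capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Lipschitz harmonic capacity is the counterpart in $\R^N$ of analytic capacity. Theorems of Tolsa and Volberg show that it is comparable to a capacity defined by positive measures. We prove that the two are equal, and that balls minimize them among sets of given volume. This extends the Ahlfors--Beurling inequality, with its sharp constant, to all dimensions. The key to the latter result is a sharp weak type inequality: among positive measures of given mass, a point mass maximizes the volume of every superlevel set of the strength of the Newtonian field. We also obtain $L^p$ versions, examine the case of equality, and show that the capacity is not subadditive when $N\geq 3$.
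\end{abstract}

\section{Introduction}

\footnotetext{\noindent 2020 \textit{Mathematics Subject Classification} 31B15, 31B05, 30C85.
\par\noindent\textit{Keywords: Lipschitz harmonic capacity, harmonic vector field, isoperimetric inequality, weak type inequality}}
The \textit{Lipschitz harmonic capacity} of a compact set $E\subset\R^N$ ($N\geq 2$) originates in work of Paramonov \cite{Par} on harmonic approximation. Let $\mathcal{H}(E)$ consist of the real functions $u$ on $\R^N$ which satisfy $|u(x)-u(y)|\leq\|x-y\|$, are harmonic on $\R^N\backslash E$, and have gradient tending to $0$ at infinity. Each such function has an expansion
\begin{equation}
u(x)=\mathrm{const}+c(u)\Gamma(x)+O(\|x\|^{1-N})\qquad(x\rightarrow\infty),\label{exp}
\end{equation}
where $\Gamma(x)=-\log\|x\|$ if $N=2$ and $\Gamma(x)=\|x\|^{2-N}/(N-2)$ if $N\geq 3$. The capacity in question is
\begin{equation*}
\kappa(E)=\sup\{c(u):u\in\mathcal{H}(E)\}.
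\end{equation*}
It vanishes precisely when $E$ is removable for Lipschitz harmonic functions; see \cite{MP}, \cite{Vol}, \cite{To2} for its theory. We write $m$ for Lebesgue measure, $B(r)=\{\|x\|<r\}$, $B=B(1)$ and $\sigma_N=Nm(B)$, and we define the volume radius $r_E$ by $m(B)r_E^N=m(E)$. A closed ball of radius $r$ has capacity $r^{N-1}$.

In the plane, the estimate of Ahlfors and Beurling \cite{AB} for the Cauchy transform of area measure has two well known consequences (see \cite{GaKh}). The analytic content of $E$ is at most $r_E$, while its analytic capacity, and indeed $\kappa(E)$, is at least $r_E$. Either statement implies the isoperimetric inequality. Gustafsson and Khavinson \cite{GK} found that, when $N\geq 3$, the homogeneous body of given volume which produces the strongest field is not a ball, so this method loses a constant factor in both statements. Gardiner, Ghergu and Sj\"{o}din recovered the sharp bound for analytic content in all dimensions in \cite{GGS}, and established an $L^p$ version of it for $1\leq p\leq 2$ in \cite{GGS2}. Wang and Zhang \cite{WZ} have recently given an $L^2$ form of the Ahlfors--Beurling estimate for volume potentials. As far as we know, the sharp bound for capacity has not been obtained in any dimension $N\geq 3$.

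We will prove this bound after first identifying $\kappa$ exactly in terms of positive measures. By a \textit{measure} we mean a finite positive Borel measure $\mu$ with compact support. Its total mass is denoted by $|\mu|$ and its potential by $U\mu=\Gamma\ast\mu$, so that $-\Delta U\mu=\sigma_N\mu$. ``Almost everywhere'' always refers to Lebesgue measure. Let
\begin{eqnarray*}
\kappa_+(E)&=&\sup\{|\mu|:\supp\mu\subset E\text{ and }\|\nabla U\mu\|\leq 1\text{ a.e. on }\R^N\},\\
\kappa^{\ast}(E)&=&\inf\{|\mu|:\|\nabla U\mu\|\geq 1\text{ a.e. on some neighbourhood of }E\}.
\end{eqnarray*}
Clearly $\kappa_+\leq\kappa$. The estimate $\kappa\leq C(N)\kappa_+$ follows from Tolsa's solution of the Painlev\'{e} problem \cite{To1} when $N=2$, and is a principal result of Volberg's monograph \cite{Vol} when $N\geq 3$. It underlies the semiadditivity of $\kappa$ and the geometric description of removable sets. Those proofs combine non-homogeneous $T(b)$ theorems with an induction on scales. Our first result is that no constant is needed.

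\begin{theorem}\label{pos}
If $E\subset\R^N$ is compact, then
\begin{equation*}
\kappa(E)=\kappa_+(E)=\kappa^{\ast}(E).
\end{equation*}
Further, there is a measure $\mu_E$ on $E$, of mass $\kappa(E)$, such that $\|\nabla U\mu_E\|\leq 1$ almost everywhere on $\R^N$ and $\|\nabla U\mu_E\|=1$ almost everywhere on $E$.
\end{theorem}

The proof uses a fixed point theorem and the maximum principle, and no singular integral theory. It relies on the fields being gradients, and so does not recover Tolsa's theorem for analytic capacity itself.

The Ahlfors--Beurling inequality takes the following form in $\R^N$.

\begin{theorem}\label{iso}
If $E\subset\R^N$ is compact, then
\begin{equation}
\kappa(E)\geq r_E^{N-1}.\label{AB}
\end{equation}
Further, if $m(E)>0$ and equality holds, then $E$ is the union of a closed ball and a set of measure zero. Thus, when $E$ is the closure of a nonempty open set, equality holds if and only if $E$ is a ball.
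\end{theorem}

If $\Omega$ is a smoothly bounded domain, then the divergence theorem shows that $\sigma_N\kappa(\overline{\Omega})$ is at most the surface area of $\partial\Omega$. Hence (\ref{AB}) strengthens the classical isoperimetric inequality. We deduce it by applying the next result to $\mu_E$. From now on
\begin{equation*}
\beta=\frac{N}{N-1}.
\end{equation*}

\begin{theorem}\label{weak}
If $\mu$ is a measure on $\R^N$, then
\begin{equation}
m(\{\|\nabla U\mu\|\geq s\})\leq m(B)\left(\frac{|\mu|}{s}\right)^{\beta}\qquad(s>0).\label{W}
\end{equation}
Equality holds for every $s$ when $\mu$ is a point mass.
\end{theorem}

This may be regarded as a spatial counterpart of Boole's identity for the Hilbert transform of a sum of point masses (see \cite{Loo}). The standard argument, in which the kernel is replaced by its modulus, gives (\ref{W}) with an extra factor $N^{\beta}$. For signed measures Theorem \ref{weak} implies (\ref{W}), in terms of total variation, with an extra factor $2$; we do not know whether this factor can be dropped. The theorem appears to be new even in the plane, where it gives the best constant in an area estimate of the type considered by Macintyre and Fuchs \cite{MF}.

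\begin{corollary}\label{poly}
If $P$ is a complex polynomial of degree $n\geq 1$, and $s>0$, then the set $\{|P'/P|\geq s\}$ has area at most $\pi n^2/s^2$. Equality holds if and only if all the zeros of $P$ coincide.
\end{corollary}

We next give an exterior counterpart of the inequalities in \cite{GGS2}. Let $\beta<p\leq\infty$, and let $q\in[1,N)$ be the dual exponent. We denote by $A_p(\R^N\backslash E)$ the space of harmonic (that is, divergence-free and curl-free) vector fields $f$ on $\R^N\backslash E$ which belong to $L^p$ and vanish at infinity, and put $\flux f=\sigma_N^{-1}\int_{\partial B(R)}f\cdot n\,d\sigma$ for large $R$. Let
\begin{eqnarray*}
\gamma_p(E)&=&\sup\{\flux f:f\in A_p(\R^N\backslash E)\text{ and }\|f\|_{L^p(\R^N\backslash E)}\leq 1\},\\
C_q(E)&=&\sigma_N^{-1}\inf\{\|\nabla\phi\|_{L^q}:\phi\in C_c^{\infty}(\R^N)\text{ and }\phi=1\text{ near }E\}.
\end{eqnarray*}
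Thus $\gamma_{\infty}$ is analytic capacity when $N=2$, and $(\sigma_NC_q)^q$ is the variational $q$-capacity.

\begin{theorem}\label{Lp}
If $E\subset\R^N$ is compact, $m(E)>0$ and $p\in(\beta,\infty]$, then
\begin{equation}
C_q(\overline{B(r_E)})\leq\gamma_p(E)\leq C_q(E).\label{sand}
\end{equation}
Further, if the first inequality is an equality, then $E$ is the union of a closed ball and a set of measure zero.
\end{theorem}

In particular, balls minimize $\gamma_p$ among sets of given volume. The inequality between the outer terms of (\ref{sand}) is the classical isocapacitary inequality.

The recent preprint \cite{Sub} shows that analytic capacity is subadditive. In view of Theorem \ref{pos} it is natural to ask whether the constant can also be removed from Volberg's semiadditivity theorem. The answer is negative.

\begin{theorem}\label{nonsub}
If $N\geq 3$, then there are disjoint closed balls $K_1,K_2,K_3$ such that $\kappa(K_1\cup K_2\cup K_3)>\kappa(K_1\cup K_2)+\kappa(K_3)$.
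\end{theorem}

Theorems \ref{pos} and \ref{weak} are proved, independently of each other, in Sections \ref{S2} and \ref{S3}. They are combined in Section \ref{S4}, and the last section deals with Theorem \ref{nonsub}. The basic facts we use about superharmonic functions may be found in \cite{AG}.

\section{Existence of extremal measures}\label{S2}

We begin with two elementary observations. Firstly, by Gauss' theorem,
\begin{equation}
|\mu|\leq R^{N-1}\quad\text{if }\supp\mu\subset B(R)\text{ and }\|\nabla U\mu\|\leq 1\text{ a.e.}\label{gauss}
\end{equation}
Secondly, if measures $\mu_j$ on a fixed compact set converge weak$^{\ast}$ to $\mu$, then
\begin{equation}
|\mu_j|\rightarrow|\mu|\quad\text{and}\quad\nabla U\mu_j\rightarrow\nabla U\mu\text{ in }L^1_{\mathrm{loc}}(\R^N).\label{conv}
\end{equation}
This is because $\nabla\Gamma(x)=-x/\|x\|^N$ is the sum of a bounded continuous kernel and a kernel of arbitrarily small $L^1$-norm.

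The extremal measure will be constructed by penalization, a familiar device in problems with gradient constraints (cf. \cite{Ev}). In our situation the penalized solutions already satisfy the constraint.

\begin{proposition}\label{exist}
If $K\subset\R^N$ is compact, then there is a measure $\mu$ on $K$ such that $\|\nabla U\mu\|\leq 1$ almost everywhere on $\R^N$, with equality almost everywhere on $K$.
\end{proposition}

\begin{proof}
For $\rho\in C(K)$ let $v_{\rho}=\Gamma\ast(\rho\chi_K)$. Then $v_{\rho}\in C^1(\R^N)$ and $\nabla v_{\rho}$ vanishes at infinity. Since $\nabla\Gamma$ is locally integrable, the Arzel\`{a}--Ascoli theorem shows that $\rho\mapsto\nabla v_{\rho}|_K$ is a compact linear operator from $C(K)$ to $(C(K))^N$. Let $k\in\mathbb{N}$. By Schauder's fixed point theorem, applied on the convex set $\{\rho\in C(K):0\leq\rho\leq k\}$, there is a function $\rho$ satisfying
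\begin{equation}
\rho=k\left(1-\|\nabla v_{\rho}\|\right)^+\quad\text{on }K.\label{pen}
\end{equation}
The set $\omega=\{\|\nabla v_{\rho}\|>1\}$ is bounded and open, and $v_{\rho}$ is harmonic on $\omega$, by (\ref{pen}). Thus $\|\nabla v_{\rho}\|$ is subharmonic on $\omega$ and equals $1$ on $\partial\omega$. The maximum principle shows that $\omega$ is empty.

Let $d\mu_k=\rho\chi_K\,dm$, and choose $R$ such that $K\subset B(R)$. Then $\|\nabla U\mu_k\|\leq 1$ everywhere, and (\ref{pen}) and (\ref{gauss}) yield
\begin{equation*}
k\int_K\left(1-\|\nabla U\mu_k\|\right)dm=|\mu_k|\leq R^{N-1}.
\end{equation*}
In view of (\ref{conv}), any weak$^{\ast}$ limit point of $(\mu_k)$ has the stated properties.
\end{proof}

The next lemma replaces the statement that a gradient vanishes at a minimum point.

\begin{lemma}\label{min}
Let $w=v-\phi$, where $v$ is superharmonic on $\R^N$ and $\phi$ is smooth. If $w$ attains its minimum at $y$, then
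\begin{equation*}
\int_B\|\nabla w(y+rx)\|\,dm(x)\rightarrow 0\qquad(r\rightarrow 0+).
\end{equation*}
\end{lemma}

\begin{proof}
We may assume that $y=0$ and $w(0)=0$. We choose $C>0$ so that $w-C\|x\|^2$ is superharmonic on $B$, and put
\begin{equation*}
w_r(x)=r^{-1}w(rx)-Cr\|x\|^2\qquad(0<r<1/3).
\end{equation*}
On $B(3)$ this function is superharmonic and at least $-9Cr$, and its mean value is at most $w_r(0)=0$. Hence $w_r\rightarrow 0$ in $L^1(B(3))$. Testing against a cut-off function, we see that the restriction $\mu_r$ of $-\sigma_N^{-1}\Delta w_r$ to $B(2)$ satisfies $|\mu_r|\rightarrow 0$. Thus $U\mu_r\rightarrow 0$ in $W^{1,1}(B(2))$. The functions $w_r-U\mu_r$ are harmonic on $B(2)$ and tend to $0$ in $L^1(B(2))$, so their gradients tend to $0$ uniformly on $B$. It follows that $\nabla w_r\rightarrow 0$ in $L^1(B)$.
\end{proof}

Here and below, $\psi_{\varepsilon}$ denotes a non-negative radial mollifier supported in $B(\varepsilon)$, and $E_{\varepsilon}=\{x:\mathrm{dist}(x,E)\leq\varepsilon\}$.

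\begin{proposition}\label{comp}
If $E\subset\R^N$ is compact, then $\kappa(E)\leq\kappa^{\ast}(E)$.
\end{proposition}

\begin{proof}
Let $u\in\mathcal{H}(E)$, where the constant in (\ref{exp}) is $0$, and let $\mu$ be a measure such that $\|\nabla U\mu\|\geq 1$ almost everywhere on an open set $W\supset E$. Suppose that $c(u)>|\mu|$. We choose $\theta\in(0,1)$ such that $\theta c(u)>|\mu|$, and $\varepsilon>0$ such that $E_{\varepsilon}\subset W$. The function $\phi=\theta u\ast\psi_{\varepsilon}$ is smooth, satisfies $\|\nabla\phi\|\leq\theta$, and equals $\theta u$ outside $E_{\varepsilon}$. Thus $w=U\mu-\phi$ is lower semicontinuous on $\R^N$ and superharmonic outside $E_{\varepsilon}$, and
\begin{equation*}
w(x)=\left(|\mu|-\theta c(u)\right)\Gamma(x)+O(\|x\|^{1-N})\qquad(x\rightarrow\infty).
\end{equation*}
At infinity $w$ tends to $+\infty$ if $N=2$, and tends to $0$ through negative values if $N\geq 3$. In either case the set where $w$ attains its infimum is nonempty and compact. This set must contain a point $y$ of $E_{\varepsilon}$, since otherwise the minimum principle would show it to be open. However, $\|\nabla w\|\geq 1-\theta$ almost everywhere near $y$, which contradicts Lemma \ref{min}. Hence $c(u)\leq|\mu|$.
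\end{proof}

\begin{proof}[Proof of Theorem \ref{pos}]
Let $\mu_j$ be the measure provided by Proposition \ref{exist} when $K=E_{1/j}$. Then $\kappa^{\ast}(E)\leq|\mu_j|$. By (\ref{gauss}), a subsequence of $(\mu_j)$ converges weak$^{\ast}$ to a measure $\mu_E$ on $E$. We see from (\ref{conv}) that $\|\nabla U\mu_E\|\leq 1$ almost everywhere, with equality almost everywhere on $E$, and that
\begin{equation*}
\kappa^{\ast}(E)\leq|\mu_E|\leq\kappa_+(E)\leq\kappa(E).
\end{equation*}
(The last inequality holds because any measure $\mu$ admissible for $\kappa_+(E)$ satisfies $U\mu\in\mathcal{H}(E)$ and $c(U\mu)=|\mu|$.) Proposition \ref{comp} shows that all four quantities are equal.
\end{proof}

\section{Proofs of Theorem \protect\ref{weak} and Corollary \protect\ref{poly}}\label{S3}

We will touch the graph of a potential from below by cones, allowing both the vertex and the slope to vary, and then apply the area formula in $\R^{N+1}$. The use of contact sets comes from the Alexandrov--Bakelman--Pucci method (see \cite{Cab}), and the integration along rays is modelled on the proof of the Heintze--Karcher inequality \cite{HK}, \cite{MR}.

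Let $v$ be superharmonic on $\R^N$, and let $y$ be a point near which $v$ is smooth. If $\nabla v(y)\neq 0$, then we write
\begin{equation*}
\nu=\frac{\nabla v(y)}{\|\nabla v(y)\|},\qquad\Pi=I-\nu\nu^T,\qquad H=D^2v(y),\qquad\alpha=\nu^TH\nu.
\end{equation*}
We denote by $T_v(y)$ the set of all $t>0$ such that
\begin{equation}
v(z)+s\|z-x\|\geq v(y)+s\|y-x\|\qquad(z\in\R^N),\label{touch}
\end{equation}
where $s=\|\nabla v(y)\|$ and $x=y+t\nabla v(y)$. This is a closed condition on $(y,t)$. We define
\begin{equation*}
\Theta_v(y)=\beta\int_{T_v(y)}\det(\Pi+tH)\,\frac{dt}{t},
\end{equation*}
and put $\Theta_v(y)=0$ if $\nabla v(y)=0$.

\begin{lemma}\label{theta}
The matrix $\Pi+tH$ is positive semidefinite when $t\in T_v(y)$, and $0\leq\Theta_v(y)\leq 1$. Further, if $\Theta_v(y)=1$, then
\begin{equation}
\alpha>0,\qquad H=\alpha\left(\nu\nu^T-\frac{\Pi}{N-1}\right)\qquad\text{and}\qquad\frac{N-1}{\alpha}\in T_v(y).\label{umb}
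\end{equation}
\end{lemma}

\begin{proof}
We may assume that $\nabla v(y)\neq 0$ and $T_v(y)\neq\emptyset$. Let $t\in T_v(y)$ and $A=\Pi+tH$. The left hand side of (\ref{touch}) has a minimum at $z=y$, where its Hessian is $H+\Pi/t$. Thus $A$ is positive semidefinite. Also, $\nu^TA\nu=t\alpha$ and $\operatorname{tr}A=N-1+t\Delta v(y)\leq N-1$, so $0\leq t\alpha\leq N-1$. We apply Hadamard's inequality in an orthonormal basis whose first vector is $\nu$, and then the arithmetic-geometric means inequality to the remaining diagonal entries, to obtain
\begin{equation}
0\leq\det A\leq t\alpha\left(1-\frac{t\alpha}{N-1}\right)^{N-1}.\label{had}
\end{equation}
If $\alpha=0$, then $\Theta_v(y)=0$. Otherwise,
\begin{equation*}
\Theta_v(y)\leq\beta\int_0^{(N-1)/\alpha}\alpha\left(1-\frac{t\alpha}{N-1}\right)^{N-1}dt=1.
\end{equation*}
If $\Theta_v(y)=1$, then almost every $t$ in $(0,(N-1)/\alpha)$ belongs to $T_v(y)$ and gives equality in the upper bound of (\ref{had}). For such $t$ the matrix $A$ must be diagonal, with its last $N-1$ entries equal to $1-t\alpha/(N-1)$. This gives the formula for $H$. The final assertion of (\ref{umb}) holds because $T_v(y)$ is closed in $(0,\infty)$.
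\end{proof}

Theorem \ref{weak} is contained in the following more precise result, the assertion about point masses being obvious.

\begin{proposition}\label{def}
If $\mu$ is a measure, $v=U\mu$ and $b>0$, then
\begin{equation}
b^{\beta}m(\{\|\nabla v\|\geq b\})+\int_{\{\|\nabla v\|<b\}\backslash\supp\mu}\|\nabla v\|^{\beta}(1-\Theta_v)\,dm\leq m(B)|\mu|^{\beta}.\label{D}
\end{equation}
\end{proposition}

\begin{proof}
We first suppose that $\mu$ has a smooth density, so that $v$ is smooth and Lipschitz on $\R^N$. We define the lower semicontinuous function
\begin{equation*}
S(x)=\sup_{z\neq x}\frac{v(x)-v(z)}{\|x-z\|}\qquad(x\in\R^N),
\end{equation*}
and note that $S\geq\|\nabla v\|$. Since $\Gamma$ is a convex decreasing function of the radius, we have $\Gamma(x)-\Gamma(z)\leq\|x\|^{1-N}\|x-z\|$. If $\supp\mu\subset B(R)$, it follows that $S(x)\leq|\mu|(\|x\|-R)^{1-N}$ when $\|x\|>R$. Hence the sets $\{S>\tau\}$ are bounded for $\tau>0$, and
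\begin{equation}
\limsup_{\tau\rightarrow 0+}\tau^{\beta}m(\{S>\tau\})\leq m(B)|\mu|^{\beta}.\label{far}
\end{equation}
Further, (\ref{touch}) implies that $v(y)-v(z)\leq s\|y-z\|$ for all $z$, so
\begin{equation}
S(y)=\|\nabla v(y)\|\quad\text{whenever }\Theta_v(y)>0.\label{cont}
\end{equation}

We now consider the smooth map
\begin{equation*}
\Phi(y,t)=\left(y+t\nabla v(y),\|\nabla v(y)\|\right)\qquad(\nabla v(y)\neq 0,\ t>0),
\end{equation*}
and the relatively closed subset $Z=\{(y,t):t\in T_v(y)\}$ of its domain. We claim that
\begin{equation}
\{(x,s):0<s<S(x)\}\subset\Phi(Z).\label{cover}
\end{equation}
To see this, let $0<s<S(x)$. The function $z\mapsto v(z)+s\|z-x\|$ tends to $+\infty$ at infinity and takes values less than $v(x)$, so it attains its minimum at some point $y\neq x$. Then $\nabla v(y)=s(x-y)/\|x-y\|$. If $t=\|x-y\|/s$, then $\Phi(y,t)=(x,s)$ and (\ref{touch}) holds, as required.

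To find the Jacobian of $\Phi$ we write $s=\|\nabla v(y)\|$, and perform a column operation followed by a row operation:
\begin{equation*}
\det\begin{pmatrix}I+tH&s\nu\\ \nu^TH&0\end{pmatrix}
=\det\begin{pmatrix}\Pi+tH&s\nu\\ \nu^TH&0\end{pmatrix}
=\det\begin{pmatrix}\Pi+tH&s\nu\\ 0&-s/t\end{pmatrix}.
\end{equation*}
Thus $|\det D\Phi|=(s/t)\det(\Pi+tH)$ on $Z$.

Let $0<\tau<b$. We integrate the function $(x,s)\mapsto\beta s^{\beta-1}\chi_{(\tau,b)}(s)$ over the left hand side of (\ref{cover}). The area formula, followed by (\ref{cont}), gives
\begin{equation*}
\int_{\{S>\tau\}}\left(\min\{S,b\}^{\beta}-\tau^{\beta}\right)dm\leq\int_{\{\tau<\|\nabla v\|<b\}}\|\nabla v\|^{\beta}\Theta_v\,dm=\int_{\{\tau<S<b\}}S^{\beta}\Theta_v\,dm.
\end{equation*}
All these integrals are finite, so we can rearrange them to obtain
\begin{equation*}
b^{\beta}m(\{S\geq b\})+\int_{\{\tau<S<b\}}S^{\beta}(1-\Theta_v)\,dm\leq\tau^{\beta}m(\{S>\tau\}).
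\end{equation*}
Letting $\tau\rightarrow 0+$, we see from Lemma \ref{theta} and (\ref{far}) that
\begin{equation}
b^{\beta}m(\{S\geq b\})+\int_{\{S<b\}}S^{\beta}(1-\Theta_v)\,dm\leq m(B)|\mu|^{\beta}.\label{DS}
\end{equation}
For fixed $\theta\in[0,1]$, the function which equals $s^{\beta}(1-\theta)$ when $0\leq s<b$, and $b^{\beta}$ when $s\geq b$, is non-decreasing in $s$. We may therefore replace $S$ by $\|\nabla v\|$ in (\ref{DS}), and (\ref{D}) follows.

For general $\mu$ let $v_{\varepsilon}=v\ast\psi_{\varepsilon}=U(\mu\ast\psi_{\varepsilon})$, where the mollifiers are dilates of a fixed one. Then $v_{\varepsilon}\leq v$ everywhere, and $\nabla v_{\varepsilon}\rightarrow\nabla v$ almost everywhere as $\varepsilon\rightarrow 0$. If $\mathrm{dist}(y,\supp\mu)>\varepsilon$, then $v_{\varepsilon}=v$ near $y$. In this case (\ref{touch}) for $v_{\varepsilon}$ implies (\ref{touch}) for $v$, whence $\Theta_{v_{\varepsilon}}(y)\leq\Theta_v(y)$. We apply (\ref{D}) to $v_{\varepsilon}$ at a level $b'<b$ and use Fatou's lemma to see that
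\begin{equation*}
(b')^{\beta}m(\{\|\nabla v\|\geq b\})+\int_{\{\|\nabla v\|<b'\}\backslash\supp\mu}\|\nabla v\|^{\beta}(1-\Theta_v)\,dm\leq m(B)|\mu|^{\beta}.
\end{equation*}
Finally, we let $b'$ increase to $b$.
\end{proof}

The integral term in (\ref{D}) allows us to analyse the case of equality.

\begin{lemma}\label{rigid}
Suppose that equality holds in (\ref{W}) for some $s>0$, and let $v=U\mu$. Let $G$ be a domain, disjoint from $\supp\mu$, on which $0<\|\nabla v\|<s$. Then there exist $a\in\R^N\backslash G$, $c>0$ and $d\in\R$ such that $v=c\Gamma(\cdot-a)+d$ throughout the annular region
\begin{equation*}
G^{\ast}=\{z:\|z-a\|=\|y-a\|\text{ for some }y\in G\}.
\end{equation*}
\end{lemma}

\begin{proof}
By Proposition \ref{def}, $\Theta_v=1$ almost everywhere on $G$. Thus (\ref{umb}) holds almost everywhere on $G$, and by continuity the formula for $H$ holds everywhere on $G$. The vector field $Y=\|\nabla v\|^{-\beta}\nabla v$ therefore satisfies
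\begin{equation*}
DY=\|\nabla v\|^{-\beta}(I-\beta\nu\nu^T)H=-\lambda I,\qquad\text{where }\lambda=\frac{\alpha\|\nabla v\|^{-\beta}}{N-1}.
\end{equation*}
If $i\neq j$, then $\partial_j\lambda=-\partial_i\partial_jY_i=0$. Hence $\lambda$ is a positive constant, and $Y(y)=-\lambda(y-a)$ for some $a\notin G$. Since $\nabla v=Y/\|Y\|^N$, we have $v=c\Gamma(\cdot-a)+d$ on $G$, where $c=\lambda^{1-N}$.

When $t=(N-1)/\alpha$, the point $x$ in (\ref{touch}) is $y+Y(y)/\lambda=a$. The last part of (\ref{umb}) thus tells us that
\begin{equation*}
v(z)\geq v(y)+\|\nabla v(y)\|\left(\|y-a\|-\|z-a\|\right)\qquad(z\in\R^N)
\end{equation*}
for almost every $y\in G$, and so for every $y\in G$ by continuity. Taking $\|z-a\|=\|y-a\|$, we see that the superharmonic function $v-c\Gamma(\cdot-a)-d$ is non-negative on the domain $G^{\ast}$. It vanishes on $G$, and hence on all of $G^{\ast}$.
\end{proof}

If $\mu\neq 0$, we can take $G$ to be the exterior of a large ball. Thus equality in (\ref{W}) implies that, for some point $a$,
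\begin{equation}
U\mu=|\mu|\,\Gamma(\cdot-a)\quad\text{near infinity}.\label{inf}
\end{equation}

\begin{proof}[Proof of Corollary \ref{poly}]
Let $\mu$ count the zeros of $P$ according to multiplicity. Then $|\mu|=n$ and $\|\nabla U\mu\|=|P'/P|$, so the inequality is a special case of (\ref{W}). If equality holds, then (\ref{inf}) shows that $P$ is a multiple of $(z-a)^n$. The converse is clear.
\end{proof}

\section{Proofs of Theorems \protect\ref{iso} and \protect\ref{Lp}}\label{S4}

Throughout this section $v=U\mu_E$, where $\mu_E$ is the measure in Theorem \ref{pos}.
\medskip

\begin{proof}[Proof of Theorem \ref{iso}]
By Theorems \ref{pos} and \ref{weak},
\begin{equation}
m(B)r_E^N=m(E)\leq m(\{\|\nabla v\|\geq 1\})\leq m(B)\kappa(E)^{\beta},\label{chain}
\end{equation}
which proves (\ref{AB}).

Now suppose that $\kappa(E)=r_E^{N-1}>0$. After a dilation we may assume that $r_E=1$. Equality holds throughout (\ref{chain}), so by (\ref{inf}) and a translation we can arrange that $v=\Gamma$ near infinity. Let $R$ be the least number such that $v=\Gamma$ on $\{\|x\|>R\}$. Since $\|\nabla v\|\leq 1$, we have $R\geq 1$.

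Suppose that $R>1$. If $E$ contained $\partial B(R)$, then the uniform measure of mass $R^{N-1}$ on this sphere would be admissible for $\kappa_+(E)$, contrary to the fact that $\kappa(E)=1$. Hence there is an open ball $G$, centred at a point of $\partial B(R)$, which is disjoint from $E\cup\overline{B}$. By analyticity $v=\Gamma$ on $G$, and so $0<\|\nabla v\|<1$ there. We apply Lemma \ref{rigid}, in which we must have $a=0$, $c=1$ and $d=0$, to see that $v=\Gamma$ on a neighbourhood of $\partial B(R)$. This contradicts the choice of $R$.

Thus $R=1$, and $\|\nabla v\|<1$ outside $\overline{B}$. Since $\|\nabla v\|=1$ almost everywhere on $E$, it follows that $m(E\backslash\overline{B})=0$. As $m(E)=m(B)$, the open set $B\backslash E$ also has measure zero, and is therefore empty. Hence $\overline{B}\subset E$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Lp}]
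Let $f\in A_p(\R^N\backslash E)$, and let $\phi\in C_c^{\infty}(\R^N)$ equal $1$ near $E$. The divergence theorem, applied to $(1-\phi)f$, shows that $\sigma_N\flux f=-\int f\cdot\nabla\phi\,dm$. The second inequality in (\ref{sand}) now follows from H\"{o}lder's inequality.

For the first inequality we use the harmonic vector field $f=-\nabla v/\kappa(E)$, which has flux $1$. If $0<s<1/\kappa(E)$, then $\|f\|>s$ almost everywhere on $E$, so Theorem \ref{weak} yields
\begin{equation}
m(\{\|f\|>s\}\backslash E)\leq m(B)\left(s^{-\beta}-r_E^N\right)^+=m(\{\|\nabla\Gamma\|>s\}\backslash B(r_E)).\label{dist}
\end{equation}
If $s\geq 1/\kappa(E)$, then the left hand side is $0$. Thus (\ref{dist}) holds for all $s>0$, and is strict when $1/\kappa(E)\leq s<r_E^{1-N}$. It follows that
\begin{equation*}
\|f\|_{L^p(\R^N\backslash E)}\leq J:=\|\nabla\Gamma\|_{L^p(\R^N\backslash B(r_E))},
\end{equation*}
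and so $\gamma_p(E)\geq 1/J$, with strict inequality unless $\kappa(E)=r_E^{N-1}$. A direct calculation, together with the formula for the $q$-capacity of a ball (see Section 2.2.4 of \cite{Maz}), shows that
\begin{equation*}
\left(\frac{\sigma_N}{J}\right)^q=\sigma_N\left(\frac{N-q}{q-1}\right)^{q-1}r_E^{N-q}=\left(\sigma_NC_q(\overline{B(r_E)})\right)^q,
\end{equation*}
where the middle expression means $\sigma_Nr_E^{N-1}$ when $q=1$. This proves (\ref{sand}), and the statement about equality follows from Theorem \ref{iso}.
\end{proof}

\section{The case of widely separated balls}\label{S5}

We now assume that $N\geq 3$. The expansion below corresponds to known formulae for the analytic capacity of a union of small discs; see Melnikov \cite{Mel}, and Younsi and Ransford \cite{YR}. In the plane the three-point interactions in such formulae have a fixed sign, since they can be expressed through Menger curvature. Theorem \ref{nonsub} reflects the loss of this positivity in higher dimensions, which was noted by Farag \cite{Far}.

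\begin{lemma}\label{balls}
Let $a_1,\ldots,a_k$ be distinct points, let $E(R)=\bigcup_i(Ra_i+\overline{B})$, and let
\begin{equation*}
\xi_i=\sum_{j\neq i}\frac{a_i-a_j}{\|a_i-a_j\|^N},\qquad\delta=R^{1-N}.
\end{equation*}
Then
\begin{equation}
\kappa(E(R))=k-\frac{\beta\delta^2}{2}\sum_{i=1}^k\|\xi_i\|^2+o(\delta^2)\qquad(R\rightarrow\infty).\label{asym}
\end{equation}
\end{lemma}

\begin{proof}
Let $X$ be the H\"{o}lder space $C^{1/2}(\partial B)$. For $g\in X$ let $Vg$ be the harmonic function outside $\overline{B}$ which vanishes at infinity and has radial derivative $-g$ on $\partial B$. By the classical estimates for the Neumann problem, $\nabla Vg$ is continuous up to $\partial B$ and bounded by $C\|g\|_X$, and the derivatives of $Vg$ of order $l=1,2$ are bounded by $C\|g\|_X\|x\|^{2-N-l}$ when $\|x\|\geq 2$. We note that $V1=\Gamma$, and that
\begin{equation}
Vg(x)=\frac{\xi\cdot x}{(N-1)\|x\|^N}\quad\text{if }g(\zeta)=\xi\cdot\zeta.\label{dip}
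\end{equation}

Given $g=(g_1,\ldots,g_k)\in X^k$, let $u=\sum_j(Vg_j)(\cdot-Ra_j)$. If $n$ denotes the exterior unit normal to $E(R)$, then
\begin{equation*}
-\frac{\partial u}{\partial n}(Ra_i+\zeta)=g_i(\zeta)+(Lg)_i(\zeta)\qquad(\zeta\in\partial B),
\end{equation*}
where $(Lg)_i$ arises from the terms with $j\neq i$, and the operator $L$ on $X^k$ has norm $O(\delta)$. For large $R$ we can thus choose $g$ so that
\begin{equation}
-\frac{\partial u}{\partial n}(Ra_i+\zeta)=1-\frac{\beta^2\delta^2}{2}\|\xi_i^{\top}\|^2,\qquad\text{where }\xi_i^{\top}=\xi_i-(\xi_i\cdot\zeta)\zeta.\label{neu}
\end{equation}
The mean value of $\|\xi_i^{\top}\|^2$ over $\partial B$ is $\|\xi_i\|^2/\beta$. Hence, by Gauss' theorem, the coefficient of $\Gamma$ in the expansion of $u$ at infinity is
\begin{equation}
c(u)=k-\frac{\beta\delta^2}{2}\sum_{i=1}^k\|\xi_i\|^2.\label{cu}
\end{equation}
Since $g_j=1+O(\delta)$ in $X$, the terms with $j\neq i$ contribute $-\delta\xi_i+o(\delta)$ to $\nabla u$ on the $i$th sphere, the error being measured in the norm of $X$. Thus $g_i(\zeta)=1-\delta\xi_i\cdot\zeta+o(\delta)$ in $X$. By (\ref{dip}), the tangential component of $\nabla u$ on this sphere is
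\begin{equation*}
-\frac{\delta\xi_i^{\top}}{N-1}-\delta\xi_i^{\top}+o(\delta)=-\beta\delta\xi_i^{\top}+o(\delta).
\end{equation*}
Combining this with (\ref{neu}), we obtain a positive number $\eta=o(\delta^2)$ such that
\begin{equation*}
1-\eta<\|\nabla u\|<1+\eta\quad\text{on }\partial E(R).
\end{equation*}

Let $F$ be the closure of $\R^N\backslash E(R)$. The maximum principle shows that $\|\nabla u\|\leq 1+\eta$ on $F$, and the restriction of $u$ to each sphere has Lipschitz constant $O(\delta)$. By dividing a line segment at the points where it meets the spheres, we see that $u$ has Lipschitz constant at most $1+\eta$ on $F$ when $R$ is large. It can be extended to $\R^N$ with the same constant, so $\kappa(E(R))\geq c(u)/(1+\eta)$.

Next, let $w\in\mathcal{H}(E(R))$ vanish at infinity. If $u-(1-\eta)w$ took a negative value on $F$, it would attain its minimum over $F$ at some point $x$ of $\partial E(R)$. This is impossible, because the vector $-\nabla u(x)$ points into $F$, by (\ref{neu}), and $u$ decreases in this direction at a rate greater than $1-\eta$. Hence $(1-\eta)w\leq u$ on $F$, and so $\kappa(E(R))\leq c(u)/(1-\eta)$. Formula (\ref{asym}) now follows from (\ref{cu}).
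\end{proof}

\begin{proof}[Proof of Theorem \ref{nonsub}]
Let $e$ be a unit vector, and let $a_1=0$, $a_2=e$ and $a_3=te$, where $t>1$. For the pair $a_1,a_2$ the sum in (\ref{asym}) equals $2$. For all three points it equals
\begin{eqnarray*}
Q&=&\left(1+t^{1-N}\right)^2+\left(1-(t-1)^{1-N}\right)^2+\left(t^{1-N}+(t-1)^{1-N}\right)^2\\
&=&2-2(N-1)t^{-N}+O(t^{-N-1})+O(t^{2-2N})\qquad(t\rightarrow\infty).
\end{eqnarray*}
Since $2N-2>N$, we can fix $t$ so large that $Q<2$. Let $K_i=Ra_i+\overline{B}$. Then $\kappa(K_3)=1$, and Lemma \ref{balls} shows that
\begin{equation*}
\kappa(K_1\cup K_2\cup K_3)-\kappa(K_1\cup K_2)-\kappa(K_3)=\frac{\beta\delta^2}{2}(2-Q)+o(\delta^2),
\end{equation*}
which is positive for all sufficiently large $R$.
\end{proof}

\end{document}
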